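\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\hF}{\widehat{\mathcal{F}}}
\newcommand{\hD}{\widehat{D}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{\mathsf{SL}}
\DeclareMathOperator{\PSL}{\mathsf{PSL}}
\DeclareMathOperator{\GL}{\mathsf{GL}}
\DeclareMathOperator{\SO}{\mathsf{SO}}
\DeclareMathOperator{\Sp}{\mathsf{Sp}}
\DeclareMathOperator{\Spin}{\mathsf{Spin}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}[section]
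\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Regular subgroups of $\SL_3(\R)$]{Finitely generated regular subgroups of $\SL_3(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated regular subgroup of $\SL_3(\R)$ is virtually free or virtually a surface group. This answers a question of Douba and Tsouvalas for finitely generated groups, and we show that without finite generation the answer is negative. The classification also holds in $\SL_d(\R)$ for $d\not\equiv 0,\pm1 \pmod 8$ and in symplectic groups, with no hyperbolicity or transversality assumption.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main problem}

The purpose of this article is to settle the following question of Douba and Tsouvalas \cite[\S 1]{DT}.

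\begin{problem}\label{prob}
Let $\Gamma$ be a regular Zariski dense subgroup of $\SL_3(\R)$. Must $\Gamma$ be virtually isomorphic to a Fuchsian group?
\end{problem}

Let us explain the terms. Write $s_1(g)\ge\dots\ge s_d(g)$ for the singular values of $g\in\SL_d(\R)$. A subgroup $\Gamma$ of $\SL_d(\R)$ is \emph{$k$-regular} if
\begin{equation}\label{eq:regular}
\frac{s_k(\gamma_n)}{s_{k+1}(\gamma_n)}\longrightarrow\infty
\end{equation}
for every sequence $(\gamma_n)$ of pairwise distinct elements of $\Gamma$. It is \emph{regular} if it is $k$-regular for all $k=1,\dots,d-1$. The name comes from Kapovich-Leeb-Porti \cite{KLP}, and the same groups are called divergent by Guichard-Wienhard \cite{GW}. By a \emph{surface group} we mean the fundamental group of a closed orientable surface of genus at least one.

In rank one, regular just means discrete. In higher rank the regular groups include the Anosov groups, for which the ratio in (\ref{eq:regular}) grows exponentially with word length, and also the relatively Anosov and the transverse groups. These three classes share a property that regular groups lack: distinct limit flags are in general position, so that the group acts on its limit set as a convergence group. This already fails for the cyclic group generated by a non-diagonalizable matrix with eigenvalues $2,2,\frac14$, which is regular.

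Canary-Tsouvalas \cite{CT} proved that Anosov subgroups of $\SL_3(\R)$ are virtually free or virtually surface groups, and Tsouvalas-Zhu \cite{TZ} did the same for relatively Anosov subgroups. For general regular groups, Douba-Tsouvalas \cite{DT} determined the regular copies of $\ZZ^2$ (they are the lattices in minimal horospherical subgroups) and deduced that a Zariski dense regular group contains none. To our knowledge Problem \ref{prob} has remained open, even for finitely presented groups.

\subsection{Subgroups of $\SL_3(\R)$}

Our main result gives a positive answer for finitely generated groups.

\begin{theorem}\label{t.main}
Let $\Gamma$ be a finitely generated regular subgroup of $\SL_3(\R)$. Then $\Gamma$ is virtually free or virtually a surface group. If $\Gamma$ is Zariski dense, then it is virtually isomorphic to a Fuchsian group.
\end{theorem}

In particular regular subgroups of $\SL_3(\R)$ are coherent. None of them is isomorphic to the free product of a surface group with $\ZZ$, or to the fundamental group of a hyperbolic $3$-manifold of finite volume. Problem \ref{prob} was motivated by the search for thin subgroups of $\SL_3(\ZZ)$ of a new isomorphism type (see \cite{kapovich}). By Theorem \ref{t.main}, any finitely generated example has to contain infinitely many elements on which $s_1/s_2$ is bounded.

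Finite generation cannot be dropped, as we prove in \S~\ref{s.example}:

\begin{theorem}\label{t.example}
There is an infinitely generated, regular, Zariski dense subgroup of $\SL_3(\R)$ having no finite index subgroup isomorphic to a Fuchsian group.
\end{theorem}

\subsection{Higher dimensions}

Sambarino asked whether Borel Anosov subgroups of $\SL_d(\R)$ are always virtually free or virtually surface groups. This was proved for $d=3,4$ in \cite{CT}, for $d\equiv2\pmod4$ by Tsouvalas \cite{tsouvalas}, and for $d\not\equiv0,\pm1\pmod8$, $d\neq 5$, by Dey \cite{dey}. Similar restrictions for symplectic groups are due to Dey-Greenberg-Riestenberg \cite{DGR} and Pozzetti-Tsouvalas \cite{PT}. See also \cite{TZ} and Evans-Riestenberg \cite{ER}. These proofs work with a boundary of the group and a transverse limit map. We show that neither is needed.

\begin{theorem}\label{t.higher}
Let $\Gamma$ be a finitely generated group satisfying one of the following:
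\begin{enumerate}
\item $\Gamma$ is a regular subgroup of $\SL_d(\R)$, and $d\not\equiv0,\pm1\pmod 8$,
\item $\Gamma$ is a $k$-regular subgroup of $\SL_{2k}(\R)$, and $k$ is odd,
\item $\Gamma$ is a $k$-regular subgroup of $\Sp_{2n}(\R)$, for some odd $k\le n$.
\end{enumerate}
Then $\Gamma$ is virtually free or virtually a surface group.
\end{theorem}

All three cases follow from a criterion valid in any semi-simple Lie group (Theorem \ref{t.criterion}). The criterion fails in $\SL_d(\R)$ when $d\equiv0,\pm1\pmod8$, and we have nothing to say about Sambarino's question in those dimensions.

\subsubsection{Outline of the argument}

One step of the proof resembles an intermediate value argument of Carvajales-Lessa-Potrie \cite{CLP}. They follow a path along which some discrete datum is forced to change: the order of two eigenvalues in \cite[Proposition 5.5]{CLP}, and the sign of the pairing between a line and a plane in \cite[Proposition 3.4]{CLP}. Somewhere along the path two moduli coincide, or the line falls into the plane. Their paths are paths of representations, available because free groups are flexible.

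Here the representation stays fixed and the path runs inside the group. If $\Gamma$ is one-ended, a long element $\gamma$ can be joined to $\gamma^{-1}$ in the Cayley graph while staying far from the identity. The discrete datum is the pattern of signs of $\gamma$, read in frames adapted to the singular value decomposition, and it changes under inversion. Regularity forbids two singular values to collide along the way. The only remaining possibility is that the frames cannot be chosen consistently, so there are loops near infinity with non-trivial monodromy. We then show that these loops behave like curves surrounding a point of the plane.

Recognizing surface groups through winding numbers is an idea of Bowditch \cite{bowditch}. We use his theorem, together with one of Dunwoody-Swenson \cite{DS}. The parity obstructions that appear in \S~\ref{ss.proofhigher} are those found for Anosov groups in \cite{tsouvalas,dey,DGR,PT}.

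\subsection{Organization of the paper}

In Section \ref{s.criterion} we define the sign of a framed element, state Theorem \ref{t.criterion}, and deduce Theorems \ref{t.main} and \ref{t.higher} from it. Section \ref{s.monodromy} contains the intermediate value argument (Proposition \ref{p.nolift}), and its first consequence: a finitely generated one-ended subgroup has finite index (Proposition \ref{p.index}). In Section \ref{s.winding} we construct the winding numbers and complete the proof of Theorem \ref{t.criterion}. Section \ref{s.example} is independent of the rest and proves Theorem \ref{t.example}.

\section{A criterion in semi-simple Lie groups}\label{s.criterion}

\subsection{Flags and frames}\label{ss.flags}

Let $\sG$ be a connected semi-simple Lie group with finite center, not necessarily linear. Fix a Cartan decomposition $\sG=\sK\exp(\mathfrak a^+)\sK$, with Cartan projection $a:\sG\to\mathfrak a^+$. Fix also a non-empty set $\theta$ of simple roots which is invariant under the opposition involution. Let $\sP$ be the associated parabolic subgroup, $\sL$ its Levi factor, and $\sM:=\sK\cap\sL$. A superscript $0$ denotes the identity component. We consider
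\[
\F:=\sG/\sP=\sK/\sM,\qquad \hF:=\sG/\sP^0=\sK/\sM^0,\qquad D:=\sM/\sM^0=\sL/\sL^0 .
\]
The projection $\hF\to\F$ is a finite regular covering. Its deck group $D$ acts on the right and commutes with $\sG$.

Let $w\in\sK$ represent the longest element of the Weyl group. It normalizes $\sL$, and $w^2\in\sM$. Hence
\[
\hD:=(\sL\cup\sL w)/\sL^0
\]
is a finite group containing $D$ with index two.

For $g\in\sG$ put $\gap(g):=\min_{\alpha\in\theta}\alpha(a(g))$, so that $\gap(g^{-1})=\gap(g)$. If $\gap(g)>0$ and $g=ke^{a(g)}k'$ with $k,k'\in\sK$, then the flag
\[
U(g):=k\sM\in\F
\]
is well defined and depends continuously on $g$. Both $\gap(g)$ and $U(g)$ depend only on the image of $g$ in the adjoint group $\Ad(\sG)$. A subgroup $\Gamma$ of $\Ad(\sG)$ is \emph{$\theta$-regular} if $\gap(\gamma)\to\infty$ as $\gamma\to\infty$. Throughout, $\gamma\to\infty$ means that $\gamma$ leaves every finite subset of the group.

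We fix a Riemannian metric on $\F$, pull it back to all coverings, and fix $\eps>0$ smaller than a quarter of its injectivity radius. The next fact is standard, see \cite[\S 5]{GGKW}.

\begin{lemma}\label{l.cartan}
Let $h$ range over a compact subset of $\sG$. As $\gap(g)\to\infty$ we have, uniformly in $h$, that $\gap(gh)\to\infty$, $\gap(hg)\to\infty$, and
\[
d(U(gh),U(g))\to0,\qquad d(U(hg),h\cdot U(g))\to0 .
\]
\end{lemma}

\begin{proof}
There is a linear representation of $\sG$ in which $\F$ is the orbit of the highest weight line, $\gap$ is $\log(s_1/s_2)$, and $U(g)$ is the longest axis of the image of the unit ball \cite[\S 3]{GGKW}. If $\gap(g_n)\to\infty$, then a subsequence of $g_n/\|g_n\|$ converges to an operator $A$ of rank one, whose image is the limit of $U(g_n)$. The operators $Ah$ and $hA$ also have rank one, with images $\operatorname{im}A$ and $h\cdot\operatorname{im}A$.
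\end{proof}

\subsection{The sign of a framed element}

A \emph{framed element} is a triple $(g,\xi,\eta)$, where $\gap(g)>0$ and $\xi,\eta\in\hF$ lie above $U(g)$ and $U(g^{-1})$ respectively.

\begin{lemma}\label{l.sign}
Let $(g,\xi,\eta)$ be a framed element, and write $\xi=l\sM^0$, $\eta=l'\sM^0$ with $l,l'\in\sK$. Then $l^{-1}gl'\in\sL w$. Its class
\[
\sgn(g,\xi,\eta)\in\hD\setminus D
\]
is a locally constant function of the triple, and $\sgn(g^{-1},\eta,\xi)=\sgn(g,\xi,\eta)^{-1}$.
\end{lemma}

\begin{proof}
If $g=ke^{a(g)}k'$, then
\[
g^{-1}=(k'^{-1}w^{-1})\,(we^{-a(g)}w^{-1})\,(wk^{-1})
\]
is a Cartan decomposition of $g^{-1}$. Therefore $l\in k\sM$ and $l'\in k'^{-1}w^{-1}\sM$, which gives $l^{-1}gl'\in\sM e^{a(g)}w^{-1}\sM\subset\sL w$. The class of this element modulo $\sL^0$ does not depend on the choice of $l$ and $l'$. It is locally constant because $\sK\to\hF$ has local sections. The last assertion is the identity $l'^{-1}g^{-1}l=(l^{-1}gl')^{-1}$.
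\end{proof}

We say that $(\sG,\theta)$ satisfies \emph{condition $\ast$} if
\begin{enumerate}
\item the order of $D$ is a power of two, and
\item no element of $\hD\setminus D$ is equal to its inverse.
\end{enumerate}

\begin{theorem}\label{t.criterion}
Suppose that $(\sG,\theta)$ satisfies condition $\ast$. Then every finitely generated $\theta$-regular subgroup of $\Ad(\sG)$ is virtually free or virtually a surface group.
\end{theorem}

\subsection{Proof of Theorems \ref{t.main} and \ref{t.higher}}\label{ss.proofhigher}

We assume Theorem \ref{t.criterion} for the moment. By Selberg's lemma we may suppose that the group $\Gamma$ in Theorem \ref{t.higher} is torsion free, so that it embeds in the adjoint group. It remains to verify condition $\ast$ in each of the three cases.

(1) Let $\sG$ be the connected double cover of $\SL_d(\R)$, and let $\theta$ consist of all simple roots. Then $\sK=\Spin(d)$, and $D=\sM$ has order $2^d$. The elements of $\hD\setminus D$ are the lifts to $\Spin(d)$ of the antidiagonal matrices in $\SO(d)$. Suppose that one of these lifts $\nu$ satisfies $\nu^2=1$. Its image in $\SO(d)$ is an antidiagonal involution, so the multiplicity $m$ of the eigenvalue $-1$ is $\lfloor d/2\rfloor$ or $\lceil d/2\rceil$, and it is even. In the Clifford algebra we have $\nu=\pm e_1\cdots e_m$, for an orthonormal basis $e_1,\dots,e_m$ of that eigenspace. Hence $\nu^2=(-1)^{m/2}$. So $4$ divides $m$, which forces $d\equiv0,\pm1\pmod 8$.

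(2) Let $\sG=\SL_{2k}(\R)$, and let $\theta$ consist of the $k$-th simple root. The group $\sL$ is block diagonal, and $D=\ZZ/2$ records the sign of the determinant of the first block. An element of $\sL w$ has the form $\nu=\left(\begin{smallmatrix}0&B\\C&0\end{smallmatrix}\right)$ with $(-1)^k\det B\det C=1$. The first block of $\nu^2$ is $BC$, whose determinant is $-1$. Thus $\nu^2\notin\sL^0$.

(3) Let $\sG=\Sp_{2n}(\R)$, with symplectic form $\Omega$, and let $\theta$ consist of the $k$-th simple root. Now $\sL\cong\GL_k(\R)\times\Sp_{2n-2k}(\R)$ is the stabilizer of two isotropic $k$-dimensional subspaces $E$ and $E'$ that are in duality. The group $D=\ZZ/2$ records the sign of the determinant on $E$. An element $\nu\in\sL w$ exchanges $E$ and $E'$, so $b(x,y):=\Omega(x,\nu y)$ is a non-degenerate bilinear form on $E$. It satisfies
\[
b(\nu^2x,y)=\Omega(\nu x,y)=-b(y,x).
\]
Taking determinants gives $\det(\nu^2|_E)=(-1)^k=-1$, and again $\nu^2\notin\sL^0$.

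This proves Theorem \ref{t.higher}. The first assertion of Theorem \ref{t.main} is case (1) with $d=3$. For the second, note that a Zariski dense group is not virtually abelian, and that free groups and surface groups of genus at least two are Fuchsian. \qed

\section{Monodromy at infinity}\label{s.monodromy}

In this section and the next we assume condition $\ast$, and $\Gamma$ is a finitely generated $\theta$-regular subgroup of $\Ad(\sG)$. We denote by $\widetilde\Gamma$ its preimage in $\sG$. Maps defined on $\Gamma$ are also regarded as maps on $\widetilde\Gamma$.

\subsection{Slow maps}

For two maps $u,u'$ from $\Gamma$ to a compact metric space, we write $u(z)\approx u'(z)$ if $d(u(z),u'(z))\to0$ as $z\to\infty$. The map $u$ is \emph{slow} if $u(zs)\approx u(z)$ for every $s\in\Gamma$. It suffices to check this for $s$ in a generating set.

The flag $U(z)$ is defined for all but finitely many $z\in\Gamma$, and we extend $U$ arbitrarily to the remaining elements. By Lemma \ref{l.cartan}, the map $U:\Gamma\to\F$ is slow, and $U(gz)\approx g\cdot U(z)$ for each $g\in\widetilde\Gamma$.

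We will use one-endedness in the following form. Let $\Gamma$ be one-ended, and let $f$ be a function on $\Gamma$ such that, for each generator $s$, the equality $f(zs)=f(z)$ holds for all but finitely many $z$. Then $f$ is constant outside a finite set.

\begin{lemma}\label{l.equivariant}
Suppose that $\Gamma$ is one-ended. Let $D'$ be a normal subgroup of $D$, and let $u:\Gamma\to\hF/D'$ be a slow lift of $U$. Then for each $g\in\widetilde\Gamma$ there is a unique $\chi(g)\in D/D'$ such that
\[
u(gz)\approx g\cdot u(z)\cdot\chi(g).
\]
The elements $g$ with $\chi(g)=1$ form a finite index subgroup of $\widetilde\Gamma$.
\end{lemma}

\begin{proof}
Since $U(gz)\approx g\cdot U(z)$, for all but finitely many $z$ there is a unique $\chi(g,z)\in D/D'$ with $d(u(gz),g\cdot u(z)\cdot\chi(g,z))<\eps$. Moreover this distance tends to zero. The maps $z\mapsto u(gz)$ and $z\mapsto g\cdot u(z)$ are both slow. Hence for each generator $s$ we have $\chi(g,zs)=\chi(g,z)$ for all but finitely many $z$, and so $\chi(g,\cdot)$ is constant outside a finite set. By uniqueness $\chi(gh)=\chi(h)\chi(g)$, which implies the last assertion.
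\end{proof}

\subsection{The intermediate value argument}

\begin{proposition}\label{p.nolift}
If $\Gamma$ is one-ended, then $U$ has no slow lift to $\hF$.
\end{proposition}

\begin{proof}
Suppose that $u:\Gamma\to\hF$ is a slow lift, and let $\Gamma_0\subset\widetilde\Gamma$ be the finite index subgroup given by Lemma \ref{l.equivariant}. It is quasi-isometric to $\Gamma$, so it is one-ended. For all but finitely many $g\in\Gamma_0$ we can define
\[
\nu(g):=\sgn(g,u(g),u(g^{-1}))\in\hD\setminus D .
\]

Fix $s\in\Gamma_0$. We claim that $\nu(gs)=\nu(g)$ for all but finitely many $g$. Choose a path $(h_t)_{0\le t\le1}$ in $\sG$ from $1$ to $s$, and put $g_t:=gh_t$. By Lemma \ref{l.cartan}, for all but finitely many $g$ and for all $t$ we have $\gap(g_t)>0$ and
\[
d(U(g_t),U(g))<\eps,\qquad d(U(g_t^{-1}),h_t^{-1}\cdot U(g^{-1}))<\eps .
\]
Let $\xi_t$ be the lift of $U(g_t)$ within distance $\eps$ of $u(g)$. Let $\eta_t$ be the lift of $U(g_t^{-1})$ within distance $\eps$ of $h_t^{-1}\cdot u(g^{-1})$. Then $(g_t,\xi_t,\eta_t)$ is a continuous path of framed elements starting at $(g,u(g),u(g^{-1}))$.

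For all but finitely many $g$ we have $\xi_1=u(gs)$, because $u$ is slow, and $\eta_1=u(s^{-1}g^{-1})$, because $\chi(s^{-1})=1$. By Lemma \ref{l.sign} the sign is constant along the path, and the claim follows.

Since $\Gamma_0$ is one-ended, $\nu$ takes a single value $\nu_0$ outside a finite set. Pick $g$ such that $g$ and $g^{-1}$ both lie outside this set. Lemma \ref{l.sign} gives
\[
\nu_0=\nu(g^{-1})=\nu(g)^{-1}=\nu_0^{-1},
\]
which contradicts condition $\ast$.
\end{proof}

\subsection{One-ended subgroups have finite index}

\begin{proposition}\label{p.index}
Every finitely generated one-ended subgroup $S$ of $\Gamma$ has finite index.
\end{proposition}

\begin{proof}
Choose a finite generating set of $\Gamma$ containing one of $S$, so that the Cayley graph $X$ of $\Gamma$ contains the Cayley graph $X_S$ of $S$. Far from the identity, the values of $U$ at the two ends of an edge are at distance less than $\eps$, and we extend $U$ to the edge by the shortest geodesic. The length of this geodesic tends to zero as the edge goes to infinity.

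Let $R$ be large. Given a loop $c$ in $X$ and a vertex $x$ with $d(x,c)>R$, we say that $c$ \emph{links} $x$ if the loop $U(x^{-1}c)$ in $\F$ does not lift to a closed loop in $\hF$. As the covering is regular, this depends only on the free homotopy class of $U(x^{-1}c)$. We make three observations.

\begin{enumerate}
\item \emph{If $x$ and $xs$ are adjacent and both at distance more than $R$ from $c$, then $c$ links both or neither.} Indeed, if $R$ is large enough, Lemma \ref{l.cartan} shows that the loops $U(s^{-1}x^{-1}c)$ and $s^{-1}\cdot U(x^{-1}c)$ are pointwise $\eps$-close. So they are freely homotopic, and the action of $s^{-1}$ on $\F$ lifts to $\hF$.

\item \emph{A given loop $c$ links only finitely many vertices.} Since $U$ is slow, the diameter of $U(x^{-1}c)$ tends to zero as $x\to\infty$.

\item \emph{For every large $r$ there is a loop $c$ in $X_S$ with $d(1,c)>r$ which links $1$.} Otherwise $U$ would lift continuously to $\hF$ on each component of the complement of a finite subgraph of $X_S$. This lift would be slow, contradicting Proposition \ref{p.nolift} applied to $S$.
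\end{enumerate}

Suppose now that $S$ has infinite index. The graph $S\backslash X$ is then infinite, connected and locally finite, so it contains a geodesic ray issuing from the trivial coset. Lift it to a path $1=x_0,x_1,x_2,\dots$ in $X$. We have $d(x_t,S)=t$. Take $c$ as in (3), with $r>2R$. Since the vertices of $c$ belong to $S$,
\[
d(x_t,c)\ge\max\{t,r-t\}>R\qquad\text{for all }t .
\]
By (1) the loop $c$ links every $x_t$, and this contradicts (2).
\end{proof}

\section{Winding numbers}\label{s.winding}

In \S\S~\ref{ss.cochain}--\ref{ss.cohomology} we suppose in addition that $\Gamma$ is one-ended. We turn the monodromy found above into a winding number modulo two, and draw two consequences from it. All chains and cochains have coefficients in $\FF_2$.

\subsection{Construction}\label{ss.cochain}

Fix a finite generating set $\Sigma$ of $\Gamma$. Let $X$ be the graph with vertex set $\Gamma$ and one edge $(x,xs)$ for each $x\in\Gamma$ and $s\in\Sigma$. Given a $1$-cochain $\omega$ on the square complex $X\times X$, a vertex $x$, and finite $1$-chains $e,f$ in $X$, we write
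\[
\omega_x(f):=\omega(\{x\}\times f),\qquad I(e,f):=\omega(\partial e\times f)+\omega(e\times\partial f).
\]
If $\alpha$ is a path from $x$ to $x'$ and $c$ is a cycle, then
\begin{equation}\label{eq:intersection}
I(\alpha,c)=\omega_x(c)+\omega_{x'}(c).
\end{equation}
One should think of $\omega_x(c)$ as the winding number of $c$ around $x$, and of $I$ as an intersection number.

\begin{proposition}\label{p.winding}
There is a $1$-cochain $\omega$ on $X\times X$, invariant under the diagonal action of $\Gamma$, with the following properties:
\begin{enumerate}
\item there is $R$ such that $I(e,f)=0$ for all edges $e,f$ at distance more than $R$,
\item for each cycle $c$, we have $\omega_x(c)=0$ for all but finitely many $x$,
\item outside any finite subgraph of $X$ there is a loop $c$ with $\omega_1(c)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $D$ is a $2$-group, it has normal subgroups $D=D_0\supset D_1\supset\dots\supset D_m=\{1\}$, each of index two in the preceding one. Let $j$ be the largest index such that $U$ has a slow lift $u$ to $Y:=\hF/D_j$. By Proposition \ref{p.nolift} we have $j<m$. Let $Y':=\hF/D_{j+1}$, and let $\tau$ be the deck involution of the double cover $Y'\to Y$. By the choice of $j$, the map $u$ has no slow lift to $Y'$. Let $v:\Gamma\to Y'$ be an arbitrary lift of $u$.

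For $s\in\Sigma$ choose $g\in\widetilde\Gamma$ above $s^{-1}$, and a representative $\kappa\in D$ of the class $\chi(g)\in D/D_j$ given by Lemma \ref{l.equivariant}. The homeomorphism $T_s(y):=g\cdot y\cdot\kappa$ of $Y'$ commutes with $\tau$, since $D_j/D_{j+1}$ is central in $D/D_{j+1}$. The projections to $Y$ of $v(s^{-1}z)$ and $T_sv(z)$ are asymptotic.

Let $x,y$ be vertices of $X$, and put $z:=x^{-1}y$. For $s,t\in\Sigma$ define
\begin{align*}
\omega(\{x\}\times(y,yt))&:=\begin{cases}0&\text{if }d(v(zt),v(z))<\eps,\\1&\text{otherwise,}\end{cases}\\
\omega((x,xs)\times\{y\})&:=\begin{cases}0&\text{if }d(v(s^{-1}z),T_sv(z))<\eps,\\1&\text{otherwise.}\end{cases}
\end{align*}
This cochain is invariant under the diagonal action. If $A=A(z)$ and $B=B(z)$ denote the two values just defined, then
\begin{equation}\label{eq:transport}
v(zt)\approx\tau^Av(z),\qquad v(s^{-1}z)\approx\tau^BT_sv(z).
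\end{equation}

To prove (1), let $e=(x,xs)$ and $f=(y,yt)$. Let $A'$ and $B'$ be the values of $\omega$ on $\{xs\}\times f$ and on $e\times\{yt\}$. Going around the square $e\times f$ in the two possible ways, (\ref{eq:transport}) gives
\[
\tau^{A'+B}\,T_sv(z)\approx v(s^{-1}zt)\approx\tau^{B'+A}\,T_sv(z).
\]
Hence $I(e,f)=A+B+A'+B'$ vanishes for all but finitely many $z$.

To prove (2), we may assume that $c$ is a loop, with consecutive vertices $y_0,\dots,y_n=y_0$. Since $u$ is slow, there are $\sigma_i=\sigma_i(x)\in\FF_2$ with $v(x^{-1}y_i)\approx\tau^{\sigma_i}v(x^{-1}y_0)$ as $x\to\infty$. For all but finitely many $x$, the value of $\omega_x$ on the $i$-th edge of $c$ is $\sigma_{i-1}+\sigma_i$. These values add up to zero.

Finally, suppose that (3) fails. Then there is a function $\sigma:\Gamma\to\FF_2$ whose coboundary agrees with $\omega_1$ on all but finitely many edges. By (\ref{eq:transport}), the map $z\mapsto\tau^{\sigma(z)}v(z)$ is a slow lift of $u$ to $Y'$. This is a contradiction.
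\end{proof}

\subsection{Cyclic subgroups separate}

The first consequence is a coarse version of the fact that a properly embedded line cuts the plane in two.

\begin{proposition}\label{p.separate}
Let $g\in\Gamma$ have infinite order, and let $J:=\langle g^2\rangle$. Then the graph $J\backslash X$ has at least two ends.
\end{proposition}

\begin{proof}
Choose a path $\alpha$ from $1$ to $g$, and define two $1$-cochains on $X$ by
\[
\beta^+(f):=\sum_{n\ge0}I(g^n\alpha,f),\qquad\beta^-(f):=\sum_{n<0}I(g^n\alpha,f).
\]
By Proposition \ref{p.winding}(1) these sums are finite, and $\beta^\pm$ is supported within bounded distance of the set $N^\pm:=\{g^{\pm n}:n\ge0\}$. Equation (\ref{eq:intersection}) and Proposition \ref{p.winding}(2) show that
\begin{equation}\label{eq:rays}
\beta^+(c)=\omega_1(c)=\beta^-(c)\qquad\text{for every cycle }c .
\end{equation}
Thus $\beta:=\beta^++\beta^-$ vanishes on cycles, and $\beta=\delta\varphi$ for some $\varphi:\Gamma\to\FF_2$.

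The cochain $\beta$ is $g$-invariant. Hence $\varphi(gx)+\varphi(x)$ does not depend on $x$, and $\varphi$ is $J$-invariant. Since $\beta$ is supported within bounded distance of $J$, the function induced by $\varphi$ on $J\backslash X$ changes value along finitely many edges only. It therefore suffices to show that this function takes each value infinitely often.

Suppose that it does not. After adding a constant to $\varphi$, its support is a finite union of $J$-orbits. We can then write $\varphi=\varphi^++\varphi^-$, with $\varphi^\pm$ supported within bounded distance of $N^\pm$. The cochain
\[
\beta^++\delta\varphi^+=\beta^-+\delta\varphi^-
\]
is supported within bounded distance of both $N^+$ and $N^-$. As $g$ has infinite order and $X$ is locally finite, its support is finite. By (\ref{eq:rays}) we get $\omega_1(c)=0$ for every loop $c$ avoiding this support, which contradicts Proposition \ref{p.winding}(3).
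\end{proof}

\subsection{An invariant cohomology class}\label{ss.cohomology}

\begin{proposition}\label{p.class}
If $\Gamma$ is finitely presented, then $H^2(\Gamma;\FF_2\Gamma)$ contains a non-zero $\Gamma$-invariant element.
\end{proposition}

\begin{proof}
Attach finitely many orbits of $2$-cells to $X$ so as to obtain the simply connected Cayley complex of a finite presentation. Then $H^2(\Gamma;\FF_2\Gamma)$ is the space of finitely supported $2$-cochains that vanish on all $2$-cycles, modulo the coboundaries of finitely supported $1$-cochains. The group $\Gamma$ acts on it by translations.

Let $b:=\delta\omega_1$. It vanishes on $2$-cycles. For a $2$-cell $C$ we have $b(\gamma C)=\omega_{\gamma^{-1}}(\partial C)$, so $b$ is finitely supported by Proposition \ref{p.winding}(2).

Suppose that $b=\delta\beta$ with $\beta$ finitely supported. Then $\omega_1+\beta$ vanishes on the boundary of each $2$-cell, and hence on every loop. This contradicts Proposition \ref{p.winding}(3), so the class of $b$ is non-zero.

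Finally, the translate of $b$ by $x\in\Gamma$ is $\delta\omega_x$. Let $\alpha$ be a path from $1$ to $x$. By (\ref{eq:intersection}), the difference between $\delta\omega_x$ and $b$ is the coboundary of $I(\alpha,\cdot)$. This $1$-cochain is finitely supported by Proposition \ref{p.winding}(1), so the class of $b$ is invariant.
\end{proof}

\subsection{Proof of Theorem \ref{t.criterion}}

We need two results on abstract groups. The first is the case of cyclic subgroups in the algebraic torus theorem.

\begin{theorem}[Dunwoody-Swenson \cite{DS}]\label{t.DS}
Let $\Gamma$ be a finitely generated, torsion free, one-ended group with Cayley graph $X$. Suppose that $J\backslash X$ has at least two ends for some infinite cyclic subgroup $J$. Then $\Gamma$ is virtually a surface group, or it splits non-trivially, as an amalgamated product or an HNN extension, over an infinite cyclic subgroup.
\end{theorem}

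\begin{theorem}[Bowditch \cite{bowditch}]\label{t.bowditch}
Let $\Gamma$ be a finitely presented group and $\FF$ a field. If $H^2(\Gamma;\FF\Gamma)$ contains a one-dimensional $\Gamma$-invariant subspace, then $\Gamma$ is virtually a surface group.
\end{theorem}

Let $\Gamma$ be a finitely generated $\theta$-regular subgroup of $\Ad(\sG)$. By Selberg's lemma we may assume that it is torsion free. By the theorems of Grushko and Stallings \cite{stallings}, a finitely generated torsion free group is either free or has a finitely generated one-ended free factor. Together with Proposition \ref{p.index}, this has two consequences:
\begin{itemize}
\item every finitely generated subgroup of infinite index in $\Gamma$ is free,
\item $\Gamma$ itself is free or one-ended.
\end{itemize}

Assume then that $\Gamma$ is one-ended. By Proposition \ref{p.separate} and Theorem \ref{t.DS}, either $\Gamma$ is virtually a surface group and we are done, or $\Gamma$ splits over an infinite cyclic subgroup.

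In the second case the vertex groups of the splitting are finitely generated, because $\Gamma$ and the edge group are. They have infinite index, since otherwise $\Gamma$ would have a bounded orbit in the Bass-Serre tree. Hence they are free groups of finite rank, and $\Gamma$ is finitely presented. Proposition \ref{p.class} and Theorem \ref{t.bowditch} now show that $\Gamma$ is virtually a surface group. \qed

\section{An infinitely generated example}\label{s.example}

In this section we prove Theorem \ref{t.example}. The example is the free product of a cyclic group with a subgroup of $\SL_2(\R)$ that has torsion of unbounded order. The ping-pong estimate is of a standard kind, compare \cite[\S 4.2]{CLP} and \cite[\S 4]{DT}.

\subsection{The first factor}

Fix a proper closed arc $E$ in $\R\mathbb{P}^1=\partial\mathbb H^2$. Choose pairwise disjoint closed half-planes $H_1,H_2,\dots$ whose boundaries at infinity lie in $E$. Seen from a point deep enough inside $H_k$, the complement of $H_k$ subtends an angle smaller than $2\pi/2^k$. Let $\bar r_k$ be the rotation by $2\pi/2^k$ about such a point. Every non-trivial power of $\bar r_k$ sends the complement of $H_k$ into $H_k$. By ping-pong, the $\bar r_k$ generate a non-elementary discrete subgroup of $\PSL_2(\R)$ with limit set contained in $E$.

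Let $\Delta$ be its preimage in $\SL_2(\R)$. We regard $\Delta$ as a subgroup of $\SL_3(\R)$ acting trivially on the second summand of $\R^3=\R^2\oplus\R e_3$. It has the following properties:
\begin{enumerate}
\item the central element $\zeta:=\operatorname{diag}(-1,-1,1)$ lies in a cyclic subgroup of $\Delta$ of order $2^{k+1}$, for every $k$,
\item the singular values of $\delta\in\Delta$ are $\|\delta\|$, $1$ and $\|\delta\|^{-1}$,
\item as $\delta\to\infty$, the operators $\delta/\|\delta\|$ accumulate only on operators of rank one, with image in $E$ and kernel of the form $\ell\oplus\R e_3$ with $\ell\in E$.
\end{enumerate}

\subsection{The second factor}

Choose a basis $(x_+,x_0,x_-)$ of $\R^3$, with dual basis $(h_+,h_0,h_-)$, such that:
\begin{enumerate}
\item[(a)] the projections of $x_\pm$ to $\R^2$ span lines not in $E$, and the kernels of $h_\pm|_{\R^2}$ are lines not in $E$,
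\item[(b)] $h_i(\delta x_j)\neq0$ for all $i,j\in\{+,-\}$ and all $\delta\in\Delta\setminus\{1\}$,
\item[(c)] no vector of the basis lies in $\R e_3$, and no form of the dual basis vanishes on $\R^2$.
\end{enumerate}
Such a basis exists. Condition (a) defines a non-empty open set of bases. Conditions (b) and (c) remove countably many proper algebraic subsets, because no $\delta\neq1$ is a scalar matrix. By (3), (a) and (b), there is $c>0$ such that
\begin{equation}\label{eq:transverse}
|h_i(\delta x_j)|\ge c\|\delta\|\qquad\text{for all }i,j\in\{+,-\}\text{ and }\delta\in\Delta\setminus\{1\}.
\end{equation}
For $\lambda>1$, let $f\in\SL_3(\R)$ have eigenvalues $\lambda,1,\lambda^{-1}$ on $x_+,x_0,x_-$.

\begin{lemma}\label{l.pingpong}
If $\lambda$ is large enough, the natural map $\Delta*\langle f\rangle\to\SL_3(\R)$ is injective and its image $\Gamma$ is regular.
\end{lemma}

\begin{proof}
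Below, $C$, $c_1$ and $c_2$ are positive constants that do not depend on $\lambda$. Fix a small $\eta>0$, so that by (\ref{eq:transverse}) we have $|h_i(\delta(x_j+r))|\ge\frac c2\|\delta\|$ whenever $\delta\neq1$ and $\|r\|\le\eta$. If $n\neq0$ has sign $i$, then $\|\lambda^{-|n|}f^n-x_i\otimes h_i\|\le C/\lambda$. Hence, for $\lambda$ large, $\delta\ne1$ and $\|r\|\le\eta$,
\begin{equation}\label{eq:step}
f^n\delta(x_j+r)=t\,(x_i+r'),\qquad\text{with }|t|\ge\tfrac c2\lambda^{|n|}\|\delta\|\text{ and }\|r'\|\le\eta .
\end{equation}

Let $\gamma=\delta_0f^{n_1}\delta_1\cdots f^{n_k}\delta_k$, where all the exponents are non-zero and only $\delta_0$ and $\delta_k$ are allowed to be trivial. Put
\[
\Pi:=\|\delta_0\|\cdots\|\delta_k\|\,\lambda^{|n_1|+\dots+|n_k|}.
\]
Apply $\gamma$ to $x_i$, where $i$ is the sign of $n_k$ (either sign if $k=0$), and use (\ref{eq:step}) repeatedly. If $\delta_k=1$, the first step is instead $f^{n_k}x_i=\lambda^{|n_k|}x_i$. We obtain $\|\gamma\|\ge c_1^{k+1}\Pi$. On the other hand, (2) gives $\|\gamma^{-1}\|\le C^{k}\Pi$. Therefore
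\[
\frac{s_1(\gamma)}{s_2(\gamma)}=\frac{\|\gamma\|^2}{\|\gamma^{-1}\|}\ge c_2^{k+1}\Pi\ge c_2\,\|\delta_0\|\cdots\|\delta_k\|\,2^{|n_1|+\dots+|n_k|},
\]
where we took $c_2\le1$ and $\lambda\ge2/c_2$.

Since $\Delta$ is discrete, the right hand side tends to infinity as $\gamma\to\infty$ in $\Delta*\langle f\rangle$. Applying this to $\gamma^{-1}$ shows that $s_2/s_3$ also tends to infinity. In particular the kernel of the map is finite. It is then trivial, since a free product of two non-trivial groups has no non-trivial finite normal subgroup.
\end{proof}

\subsection{Proof of Theorem \ref{t.example}}

Let $\Gamma$ be given by Lemma \ref{l.pingpong}. It is infinitely generated, because it surjects onto the free product of the groups $\langle\bar r_k\rangle$.

We first check that $\Gamma$ is Zariski dense. The identity component $\mathsf H$ of its Zariski closure contains $\SL_2(\R)$. So the only non-trivial subspaces that $\mathsf H$ could preserve are $\R e_3$ and $\R^2$. Since $f$ normalizes $\mathsf H$, it would preserve such a subspace too, and this is excluded by (c). Thus $\mathsf H$ is irreducible. A proper connected irreducible subgroup of $\SL_3(\R)$ preserves a non-degenerate quadratic form, and $\SL_2(\R)$ preserves none. Hence $\mathsf H=\SL_3(\R)$.

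Now let $\Gamma'$ be a subgroup of finite index $N$ in $\Gamma$. It contains $\gamma^{N!}$ for every $\gamma\in\Gamma$. Choose $k$ such that $2^{k+1}$ does not divide $N!$. Then $\Gamma'$ meets the cyclic group of order $2^{k+1}$ in (1) non-trivially, so it contains $\zeta$. The centralizer of $\zeta$ in $\Gamma'$ contains $\Gamma'\cap\Delta$, which is not abelian. In a Fuchsian group the centralizer of a non-trivial element is abelian. Therefore $\Gamma'$ is not isomorphic to a Fuchsian group. \qed

\end{document}
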